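\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,natbib,times}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{\sc Proposition}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathrm{P}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\noindent{\Large\bf Lattice Hardness for Balancing Random Set Systems\\ and Gaussian Vectors}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small\noindent{\sc Abstract:}
A random system of $m$ sets on at least $Cm\log m$ elements usually has a
two-coloring that splits every set as evenly as its size permits. The known
proofs are Fourier analytic, and it has been open whether such a coloring can
be found efficiently. This article shows that it cannot, unless lattice
problems can be approximated to polynomial factors in the worst case. The
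result covers every polynomial number of elements $n\geq m$, in dense and sparse
systems alike, and rules out even an inverse polynomial chance of success. We
then consider approximate balance under the learning with errors assumption.
For dense set systems, root mean square discrepancy cannot be brought within a
factor $4/3$ of its optimum. For standard Gaussian vectors it cannot be brought
below any constant less than two, whereas earlier reductions from polynomial
hardness applied only to polynomially small discrepancy. Each proof draws the
columns of a matrix from their conditional distribution given a linear
statistic, and lets a cryptographic challenge supply the statistic.
Applications are given to market split programs and to exact conditional
inference in logistic regression.}

\section{Introduction}

This article is about dividing $n$ items into two groups that agree on $m$
measurements. The items are the columns of an $m\times n$ matrix $B$, a division
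is a {\it signing} $x\in\{-1,1\}^n$, and its {\it discrepancy} is
$\|Bx\|_\infty$. When $B$ is binary its rows are sets, $x$ is a coloring, and
discrepancy at most one means that every set is split as evenly as possible.

For random $B$, such colorings exist as soon as $n$ is a large multiple of
$m\log m$ \citep{Pot,ANW}. Efficient algorithms are far behind: for dense
systems and polynomial $n$ they guarantee only discrepancy of order $\sqrt m$.
Whether the optimal colorings can be found has been open since the first
existence theorems at polynomial $n$ \citep{HR,FS}, and \citet{ANW} conjecture
that reaching constant discrepancy is computationally hard. We prove hardness
of finding the optimal colorings from a standard worst-case assumption.

A small example shows the approach. Suppose that we hold random residues
$a_1,\ldots,a_n$ modulo $2^k$ and want signs under which they sum to zero. Write
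the binary digits of $a_i$ down column $i$ of $B$, so that
\begin{equation}\label{basic}
a_i = g'b_i \quad\text{with}\quad g = [1,2,\ldots,2^{k-1}]'.
\end{equation}
The entries of $B$ are fair coins, and $Bx=0$ implies $\sum_i x_ia_i=0$. Rather
than computing a statistic from a random column, we have used an {\it inverse
model}: the statistic comes first and the column is drawn given its value.
With vector-valued $a_i$, finding such signs is a standard hard problem.

The example falls short because a row with an odd sum can never be balanced
exactly. An optimal coloring leaves errors of $\pm1$ in about half of the rows,
the coloring algorithm chooses their signs, and $g$ magnifies them. Our remedy
is to condition a second time. We first draw row parities, next place the
challenge in rows that are to be even, and finally use linear algebra to select
columns with those parities. The algorithm is shown something close enough to an
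ordinary random set system, and it must balance the challenge rows exactly.

For approximate balance, or for Gaussian columns, no row need sum to zero. Here
we give the statistics a hidden factor structure of low dimension $d$. A
signing then determines the signed sum, up to a small error and modulo a
lattice, through a score in $\Z_q^d$. There are too few scores for any of them
to produce a short vector. Hence there are matrices that look random but have no
well-balanced signing at all.

There are two main contributions. First, Proposition \ref{sets} shows that
finding a coloring of discrepancy at most one in a random set system is as hard
as worst-case lattice approximation. Second, Propositions \ref{gauss} and
\ref{rms} show that root mean square discrepancy $\|Bx\|_2/\sqrt m$ cannot
efficiently be brought to $2-\epsilon$ for Gaussian matrices, or to $0.95$ for
dense set systems, whose optimum is about $0.707$. Section \ref{background}
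reviews earlier work and states the assumptions, Section \ref{model} builds the
inverse models, Section \ref{hardness} gives the reductions, and Section
\ref{examples} contains applications.

\subsection{Matrix models and conventions}

Columns are always independent. In the {\it Bernoulli model}, entries are
independent and equal to one with probability $p\le1/2$, and otherwise zero. In the
{\it regular model}, each column is uniform over binary vectors with exactly
$t=pm$ ones. In the {\it Gaussian model}, entries are independent
$\mathrm N(0,1)$.

An algorithm is {\it efficient} if it runs in randomized polynomial time. A
probability is {\it noticeable} if it exceeds some inverse polynomial in all
large dimensions, and {\it negligible} if it is eventually below every inverse
polynomial. The parameters $n$ and $p$ are efficiently computable functions of
$m$. As is usual for Gaussian inputs, real numbers are handled to polynomially
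many bits, and we suppress the negligible errors that result. Logarithms are
natural unless marked, and distance between distributions means total variation.

\section{Background}\label{background}

This section summarizes what is known about random discrepancy, and then states
the two lattice results on which we rely.

\subsection{Discrepancy of random matrices}

\citet{EL} introduced the regular model and obtained constant discrepancy when
$n$ is much larger than $m^t$. Fourier arguments related to those of \citet{KLP}
then reduced $n$ to a polynomial in $m$. \citet{HR} obtained discrepancy at most one
in the Bernoulli model, and \citet{FS} proved a local limit theorem that covers
the regular model. \citet{Pot} showed that $n\ge Cm\log m$ suffices for
discrepancy at most one when $p=1/2$, and \citet{ANW} extended this to all $p$. None of
these Fourier arguments yields an efficient algorithm. The constructive bounds
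are $O(\sqrt m)$ in general \citep{Ban,LM} and $O(\sqrt t)$ in the regular model
when $t$ is not very small \citep{BM}.

The Gaussian problem is also known as the symmetric binary perceptron
\citep{APZ}. Its optimum is of order $\sqrt n\,2^{-n/m}$ when $m=o(n)$
\citep{TMR}, and \citet{GKPX} exhibit barriers for stable algorithms. The work
closest to ours is that of \citet{VV}, who reduce worst-case lattice problems to
Gaussian balancing. Their reduction needs the signed sum to be polynomially
smaller than a single column. Under polynomial hardness assumptions, this and
the work of \citet{BRVV} rule out discrepancy $m^{-\epsilon}$; see
\citet[Section 3.2]{BRV} for a recent summary. Such a bound says nothing about
set systems, where one odd set already forces discrepancy at least one.

\subsection{Lattice problems}

The shortest independent vectors problem (SIVP) asks for $d$ linearly
independent vectors in a given $d$-dimensional lattice, with the longest as
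short as possible. No efficient classical or quantum algorithm is known to
approximate it within any polynomial factor. We use two standard consequences of
its hardness. In both, all parameters are polynomially bounded in $d$.

\medskip\noindent{\it Short integer solutions (SIS).} For prime $q\ge8dN$ and
uniform $A\in\Z_q^{d\times N}$, no efficient algorithm finds a nonzero
$z\in\{-1,0,1\}^N$ with $Az\equiv0 \pmod q$ with noticeable probability.

\medskip\noindent{\it Learning with errors (LWE).} Let $q\ge d^2$ be prime, let
$S\in\Z_q^{r\times d}$ and $A\in\Z_q^{d\times n}$ be uniform, and let $E$ have
independent $\mathrm N(0,d)$ entries rounded to integers. No efficient algorithm
distinguishes
\begin{equation}\label{lwe}
U = SA+E \pmod q
\end{equation}
from a uniform matrix with noticeable advantage.

\medskip
If SIS fails, then an efficient algorithm approximates SIVP within a polynomial
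factor on every lattice \citep{Ajt,MR}. If LWE fails, then a polynomial-time
quantum algorithm does so, by the theorem of \citet{Reg} and a hybrid argument
over the rows of $U$. With all but negligible probability every entry of $E$ has
magnitude at most $d$, and we work on this event without further comment.

Several of our tools are familiar from this literature. The vector $g$ in
(\ref{basic}) is the gadget of \citet{MP}, and \citet{BLMR} use such encodings
to replace uniform matrices by binary ones. Substituting the nearly low rank
matrix (\ref{lwe}) for a uniform one is the lossy matrix technique of
\citet{GKPV}. Drawing a Gaussian vector given its residue modulo a lattice is a
step in the reduction of \citet{VV}. What we add is control of parity, which
gives exact balance in Proposition \ref{sets} and the factor of two in
Proposition \ref{gauss}, together with the counting arguments that reach
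constant discrepancy.

\section{Modeling}\label{model}

We need three sampling results. Section \ref{binmodel} draws binary columns
given a modular statistic, Section \ref{parmodel} conditions a sample on its row
parities, and Section \ref{gaussmodel} draws Gaussian columns given their residue
modulo a coarse lattice.

\subsection{An inverse model for binary columns}\label{binmodel}

Binary digits have density one half. For smaller densities we repeat each power
of two. Given an odd prime $q$, set $k=\lceil\log_2q\rceil$ and
$\ell=k\lceil2d/p\rceil$, and let $g\in\Z^\ell$ contain each of
$1,2,\ldots,2^{k-1}$ exactly $\lceil2d/p\rceil$ times.

\begin{prop}\label{binary}
If $b\in\{0,1\}^\ell$ has independent Bernoulli$(p)$ entries, then
$|q\,\pr(g'b\equiv a)-1|\le qe^{-d}$ for every $a\in\Z_q$. The distribution of
$b$ given $g'b\equiv a$ can be sampled in time polynomial in $\ell$ and $q$.
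\end{prop}
\begin{proof}
Fix $\xi\not\equiv0$. The distance from $\xi/q$ to the integers is at least
$1/q$, and as long as it is below $1/4$ it doubles when $\xi$ is doubled. Hence
some $j<k$ has $\cos\theta\le0$ for $\theta=2\pi2^j\xi/q$. For this $j$,
\[
|1-p+pe^{i\theta}|^2 = 1-2p(1-p)(1-\cos\theta)\le e^{-p}.
\]
As $2^j$ appears at least $2d/p$ times in $g$, we get
$|\E e^{2\pi i\xi g'b/q}|\le e^{-d}$, and Fourier inversion gives the first
claim. To sample, tabulate the distribution modulo $q$ of each partial sum of
$g'b$, and draw the entries of $b$ in reverse order.
\end{proof}

Thus if $a$ is uniform and $b$ is drawn given $g'b\equiv a$, the pair $(a,b)$ is
within distance $qe^{-d}$ of a pair in which $b$ is exactly Bernoulli and
$a\equiv g'b$.

\subsection{Conditioning on row parities}\label{parmodel}

Columns that encode a challenge cannot be edited, but we may choose among them.
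Let $P$ be a distribution on integer columns, let $H$ be a set of $h$ rows, and
write $\pi(b)\in\F_2^h$ for the entries of $b$ in $H$ modulo two. For a matrix
$B$, let $\pi(B)$ be the sum of $\pi(b)$ over its columns.

Given a target $s\in\F_2^h$ and independent draws $b_1,\ldots,b_{2n}$ from $P$,
{\it parity selection} chooses $T\subseteq\{1,\ldots,2n\}$ uniformly among the
solutions of $\sum_{i\in T}\pi(b_i)=s$. This takes one Gaussian elimination. If
a solution exists and $|T|=n$, it returns the columns indexed by $T$ in their
original order. Otherwise it fails.

\begin{prop}\label{select}
Suppose that $\pi(b_1),\ldots,\pi(b_n)$ span $\F_2^h$ with probability at least
$1/2$. Then parity selection returns each matrix $B$ having $\pi(B)=s$ with
probability at least $2^hP^n(B)/(4\sqrt n)$. In particular,
$P^n\{\pi(B)=s\}\le4\sqrt n\,2^{-h}$.
\end{prop}
\begin{proof}
Fix $T$ of size $n$. With probability at least $P^n(B)/2$, the columns in $T$
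form $B$ and the parities of the other $n$ columns span $\F_2^h$. On this event
there are exactly $2^{2n-h}$ solutions, and $T$ is one of them. Summing over the
$\binom{2n}{n}\ge4^n/(2\sqrt n)$ choices of $T$ gives the first claim. Summing
that claim over $B$ gives the second.
\end{proof}

The spanning condition holds in both of our set system models.

\begin{prop}\label{span}
In the Bernoulli and regular models, the condition of Proposition \ref{select}
holds whenever $m\ge8$, $1/p\le h\le m/2$, and $n\ge6h\log(4h)$.
\end{prop}
\begin{proof}
Take $J\subseteq H$ of size $w\ge1$, and pair each row of $J$ with a distinct
row outside $J$. Let $Y$ count the pairs on which a random column takes two
different values. In both models $\E Y\ge2wp(1-p)\ge wp$. In the Bernoulli model
$\E Y(Y-1)\le(\E Y)^2$, while in the regular model
\[
\E Y(Y-1)=\frac{4w(w-1)\,t(t-1)(m-t)(m-t-1)}{m(m-1)(m-2)(m-3)}\le2(\E Y)^2 .
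\]
Hence $\pr(Y>0)\ge\E Y/(1+2\E Y)\ge\min(1,wp)/3\ge w/(3h)$. Swapping the entries
of the first unequal pair preserves the distribution of the column and changes
the parity of its sum over $J$. That sum is therefore odd with probability at
least $w/(6h)$. Spanning fails only if some nonempty $J$ has an even sum in all
$n$ columns, which has probability at most
$\sum_{w\ge1}\binom hw e^{-nw/(6h)}\le(1+1/(4h))^h-1<1/2$.
\end{proof}

\subsection{An inverse model for Gaussian columns}\label{gaussmodel}

For Gaussian columns the statistic is the residue modulo a lattice. We want the
lattice as coarse as possible while the residue remains nearly uniform. Random
lattices are known to reach determinant $\sqrt{2\pi e}$ per dimension in this
sense \citep{LLB,DDRT}. We give a short proof, by the usual soft covering
argument, for a family that is also easy to sample.

One elementary bound is used repeatedly. If $\phi$ is a unimodal density on
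$\R$, then comparing all but the largest term with an integral gives
\begin{equation}\label{riemann}
\sigma\sum_{j\in\Z}\phi(y+j\sigma)\le1+\sigma\max\phi
\qquad\text{for all $y\in\R$ and $\sigma>0$.}
\end{equation}

\begin{prop}\label{lattice}
For each $\eta>0$ there are $c,\kappa>0$ such that, for all large $k$, one can
generate a random lattice $\Lambda\supseteq c\Z^k$ with the following properties.
\begin{itemize}
\item[(i)] It has a basis with entries in $[0,c]$, and
$\det\Lambda\ge(2\pi e)^{k/2}e^{-\eta k}$.
\item[(ii)] For $v\sim\mathrm N(0,I_k)$, the distance of $v\bmod\Lambda$ from the
uniform distribution has expectation at most $e^{-\kappa k}$.
\item[(iii)] Generating $\Lambda$, and drawing $v$ given $v\bmod\Lambda$, both
take time $e^{O(k)}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\psi$ be the density of a standard normal modulo $c$, and let $h_c\le\log c$
be its entropy. The deficit $\frac12\log(2\pi e)-h_c$ is at most the entropy of
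the nearest multiple of $c$ to a standard normal, so we can fix $c$ large enough
that the deficit is at most $\eta/4$. Put $M=c^ke^{-k(h_c-\eta/4)}\ge1$, take a
prime $Q$ between $e^{\eta k/4}M$ and twice that number, and set
\[
\Lambda=c\,(\Z^k+\Z\gamma/Q),\qquad\gamma\text{ uniform on }\Z_Q^k .
\]
Then $\det\Lambda\ge c^k/Q\ge\frac12e^{k(h_c-\eta/2)}$, which gives the bound in
(i) for large $k$. If $\gamma\ne0$, multiply it modulo $Q$ so that some entry
$\gamma_j$ is one. Replacing column $j$ of $cI$ by $c\gamma/Q$ then gives the
basis. If $\gamma=0$, use $cI$.

For (ii), let $f(y)=c^k\prod_i\psi(y_i)$ be the density of $v$ on the torus
$(\R/c\Z)^k$, relative to the uniform distribution. The corresponding density of
$v\bmod\Lambda$ is $F(y)=Q^{-1}\sum_{j\in\Z_Q}f(y+cj\gamma/Q)$. Write
$f=f_1+f_2$ with $f_1=f\,1\{f\le M\}$, and split $F=F_1+F_2$ accordingly. Below,
$y$ is uniform on the torus and independent of $\gamma$. Since $\log\psi$ is
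bounded, Hoeffding's inequality gives $\E F_2(y)=\E f_2(y)\le e^{-\kappa_0k}$ for
some $\kappa_0>0$.

Now expand $F_1^2$. The diagonal terms contribute at most $M/Q$ to its
expectation. For $j\ne j'$ the vector $(j'-j)\gamma$ is uniform, so the remaining
terms contribute at most $\E[f(y)f(y+c\gamma/Q)]$. Averaging first over $\gamma$
and using (\ref{riemann}) with $\sigma=c/Q$ bounds this by $(1+c/Q)^k$. Therefore
\[
\E(F_1-1)^2\le M/Q+(1+c/Q)^k-1+2e^{-\kappa_0k}.
\]
As $Q\ge e^{\eta k/4}M$, the right side is exponentially small in $k$. So is
$\E|F-1|\le\{\E(F_1-1)^2\}^{1/2}+\E F_2$, which proves (ii).

For (iii), given a representative $y$ of the residue, choose $j\in\Z_Q$ with
probability proportional to $f(y+cj\gamma/Q)$. Then draw each coordinate of $v$
from a one-dimensional normal conditioned on its residue modulo $c$. The cost is
polynomial in $Q=e^{O(k)}$.
\end{proof}

\section{Hardness}\label{hardness}

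Section \ref{optimal} turns an optimal coloring into a short integer solution.
Sections \ref{gausssec} and \ref{rmssec} turn an approximately balanced signing
into a test against (\ref{lwe}). Each reduction calls the balancing algorithm
once.

\subsection{Optimal colorings of random set systems}\label{optimal}

Our first result allows the algorithm to give up on a number of sets.

\begin{prop}\label{sets}
Assume SIS, and fix $0<\delta<1$ and $C\ge1$. Let $B$ follow the Bernoulli or
regular model with $m\le n\le m^C$ and $m^{\delta-1}\le p\le1/2$. Then no
efficient algorithm has a noticeable probability of finding $x\in\{-1,1\}^n$ such
that $|(Bx)_j|\le1$ for all but $(mp)^{1-\delta}$ rows $j$. In particular, none
has a noticeable probability of reaching $\|Bx\|_\infty\le1$.
\end{prop}
\begin{proof}
Suppose that some efficient algorithm succeeds with noticeable probability
$\epsilon$. Given $d$, put $m=d^K$ for a fixed integer $K\ge4/\delta^2$, so that
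$(mp)^\delta\ge d^4$. Let $N=2nm^2$ and let $q$ be the least prime above $8dN$.
Take $g$ and $\ell$ from Section \ref{binmodel}, and put $h=4d\ell$. Since
$\log q=O(\log d)$, for large $d$ we have
\begin{equation}\label{sizes}
1/p\le h\le d^3/p\le m/d\qquad\text{and}\qquad h(mp)^{1-\delta}/m\le1/d .
\end{equation}
In particular Proposition \ref{span} applies. Given a uniform
$A=[a_1\cdots a_N]\in\Z_q^{d\times N}$, proceed as follows.
\begin{enumerate}
\item Choose a uniform set $H$ of $h$ rows and a uniform $s\in\F_2^h$. Fail if
$s$ has fewer than $d\ell$ zeros. Otherwise arrange $d\ell$ rows at which $s$ is
zero into $d$ blocks of length $\ell$. Let $G$ be the $d\times m$ matrix whose
$j$th row is $g$ on block $j$ and zero elsewhere.
\item For each $i\le N$, draw a Bernoulli$(p)$ column $b_i$ conditional on
$Gb_i\equiv a_i \pmod q$, by applying Proposition \ref{binary} to each block.
\item Divide these columns into $2n$ batches of $m^2$. From each batch keep the
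first column or, in the regular model, the first with exactly $t$ ones, failing
if there is none.
\item Apply parity selection with target $s$ to the $2n$ retained columns. Pass
the resulting matrix $B$ to the algorithm and receive $x$.
\end{enumerate}
Suppose that $|(Bx)_j|\le1$ for all $j\in H$. Each row used by $G$ has an even
sum, so its signed sum is even and must be zero. Hence $GBx=0$. Placing the
entries of $x$ at the original indices of the selected columns, with zeros
elsewhere, gives a nonzero $z\in\{-1,0,1\}^N$ with $Az\equiv0$.

It remains to bound the chance of this event from below. By Proposition
\ref{binary}, at a cost of $Ndqe^{-d}$ in probability we may treat the $b_i$ as
independent Bernoulli columns that are independent of $H$ and $s$. In the regular
model $t$ is a mode of the Binomial$(m,p)$ distribution, so each column has $t$
ones with probability at least $1/(m+1)$. Step 3 therefore fails with negligible
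probability. Up to a negligible error, the retained columns are thus independent
draws from the intended column distribution $P$.

Call $B$ {\it usable} if at least $h/4$ of its rows in $H$ have even sums. Given
$H$, the target $s$ equals $\pi(B)$ with probability $2^{-h}$. By Proposition
\ref{select}, each usable $B$ therefore reaches the algorithm with probability at
least $P^n(B)/(4\sqrt n)$.

Now compare with the experiment in which $B\sim P^n$ is independent of $H$. There
the algorithm succeeds with probability $\epsilon$. Given success, (\ref{sizes})
shows that $H$ avoids the exceptional rows with probability at least $1/2$. The
last claim of Proposition \ref{select} and Hoeffding's inequality bound the
chance that $B$ is not usable by $4\sqrt n\,e^{-h/8}$. Our procedure therefore
solves SIS with probability at least $\epsilon/(8\sqrt n)$, less a negligible
amount. This is noticeable, contrary to assumption.
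\end{proof}

\subsection{Gaussian vectors}\label{gausssec}

For Gaussian matrices we construct an indistinguishable alternative under which
no good signing exists. The constant two appears because changing the sign of a
column moves the sum by twice that column.

\begin{prop}\label{gauss}
Assume LWE, and fix $0<\Delta<2$ and $C\ge1$. Let $V$ follow the Gaussian model
with $m\le n\le m^C$. Then no efficient algorithm has a noticeable probability of
finding $x\in\{-1,1\}^n$ with $\|Vx\|_2\le\Delta\sqrt m$. In particular, none has
a noticeable probability of reaching $\|Vx\|_\infty\le\Delta$.
\end{prop}
\begin{proof}
Suppose that an efficient algorithm succeeds with noticeable probability
$\epsilon$. Given $d$, put $m=d^2$ and let $q$ be the least prime above $m^2n$.
Fix $\eta>0$ with $\Delta e^\eta<2$. Draw $\Lambda$ from Proposition \ref{lattice},
with $k=O(\log m)$ large enough that $mne^{-\kappa k}\le\epsilon/2$. Let
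$r=k\lfloor m/k\rfloor$, let $\LL\subset\R^r$ be the product of $r/k$ copies of
$\Lambda$, and let $L$ be its block diagonal basis.

Given $U=[u_1\cdots u_n]\in\Z_q^{r\times n}$, build $V$ as follows. Its first $d$
columns and last $m-r$ rows are fresh standard normals. Write $v_i$ for the first
$r$ entries of column $i$. For $i>d$, take $w_i$ uniform on $[0,1)^r$ and draw
$v_i$ from $\mathrm N(0,I_r)$ conditional on
\begin{equation}\label{coset}
v_i\equiv L(u_i+w_i)/q \pmod{\LL}.
\end{equation}
This takes polynomial time. If $U$ is uniform then so are the residues in
(\ref{coset}), and $V$ is within distance $\epsilon/2$ of the Gaussian model. The
algorithm then succeeds with probability at least $\epsilon/2$.

Now let $U$ follow (\ref{lwe}). For a signing $x$, define
$T=\{i>d:x_i=-1\}$ and the score $z=\sum_{i\in T}a_i\in\Z_q^d$, where $a_i$ is
column $i$ of $A$. By (\ref{coset}), the distance from $\sum_{i\in T}v_i$ to
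$LSz/q+\LL$ is at most $\sqrt m\,ck\,n(d+1)/q$, which is below $1/2$ for large $d$.
Also
\[
\sum_{i\le n}x_iv_i=\xi+\sum_{i>d}v_i-2\sum_{i\in T}v_i,
\qquad\text{where }\xi=\sum_{i\le d}x_iv_i .
\]
Let $\mathcal B$ be the centered ball of radius $\Delta\sqrt m+1$ in $\R^r$. Any
successful signing must then satisfy
\begin{equation}\label{event}
\xi+\sum_{i>d}v_i-2LSz/q\ \in\ 2\LL+\mathcal B .
\end{equation}
This event depends on $x$ only through $x_1,\ldots,x_d$ and $z$, for which there
are $(2q)^d=e^{o(m)}$ possibilities.

Fix one of them. Then $\xi\sim\mathrm N(0,dI_r)$ is independent of everything
else in (\ref{event}). The lattice $2\LL$ is a union of $(2c)^r/\det(2\LL)$
cosets of $2c\Z^r$. Applying (\ref{riemann}) with $\sigma=2c$ in each coordinate,
the density of $\xi$ summed over any translate of $2\LL$ is at most
$(1+c/\sqrt d)^r/\det(2\LL)$. Since
$\mathrm{vol}(\mathcal B)\le(2\pi e/r)^{r/2}(\Delta\sqrt m+1)^r$, the probability
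of (\ref{event}) is at most
\[
\Big(1+\frac c{\sqrt d}\Big)^r\frac{\mathrm{vol}(\mathcal B)}{2^r\det\LL}
\le\Big(\frac{\Delta e^\eta}2\Big)^re^{o(m)} .
\]
A union bound shows that a successful signing exists with only negligible
probability. Running the algorithm and checking its output thus distinguishes
(\ref{lwe}) from uniform with noticeable advantage.
\end{proof}

\subsection{Approximate balance for dense set systems}\label{rmssec}

When $p=1/2$ and $n$ is a large multiple of $m\log m$ or more, an optimal coloring
has $\|Bx\|_2^2$ equal to the number of odd rows. Its root mean square discrepancy
is therefore close to $1/\sqrt2$. The next result shows that a factor of $4/3$
above this is out of reach.

\begin{prop}\label{rms}
Assume LWE, and fix $C\ge1$. Let $B$ follow the Bernoulli model with $p=1/2$ and
$m\le n\le m^C$. Then no efficient algorithm has a noticeable probability of
finding $x\in\{-1,1\}^n$ with $\|Bx\|_2\le0.95\sqrt m$.
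\end{prop}
\begin{proof}
Put $m=d^2$, $k=\lceil100\log_2(4n+1)\rceil$ and $r=\lfloor m/k\rfloor$, and let
$q$ be the least prime above $2^k(d+1)$. Arrange $rk$ of the rows in $r$ blocks of
length $k$. Given $U\in\Z_q^{r\times n}$, fill block $j$ of each column $i>2d$ with
the binary digits of $y_{ji}=\lfloor2^k(u_{ji}+w_{ji})/q\rfloor$, where $w_{ji}$
is uniform on $[0,1)$. Fill all other entries with fair coins. If $U$ is uniform,
then $B$ follows the Bernoulli model exactly. As before, it suffices to show that
under (\ref{lwe}) a successful signing exists with negligible probability.

Under (\ref{lwe}), $y_{ji}$ is within $2$ of $2^k(Sa_i)_j/q$ modulo $2^k$. For a
signing $x$, put $T=\{i>2d:x_i=-1\}$, $z=\sum_{i\in T}a_i$ and $\rho=Bx$. Let
$\rho_{(j)}$ and $\xi_{(j)}$ be the $j$th blocks of $\rho$ and of
$\xi=\sum_{i\le2d}x_ib_i$. With $g$ as in (\ref{basic}), we have for every $j$ that
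\begin{equation}\label{window}
g'\xi_{(j)}\ \text{ is within $4n$ of }\
g'\rho_{(j)}-\sum_{i>2d}y_{ji}+2^{k+1}(Sz)_j/q \pmod{2^{k+1}}.
\end{equation}

Condition on $S$, on the columns $i>2d$, and on the $m\times d$ binary matrix $D$
with columns $b_{2l-1}+b_{2l}\bmod2$. This fixes all row parities of $B$. Except
with probability $m^22^{-d}$, the rows of $D$ are distinct, and we assume that
they are. Fix the signs $x_1,\ldots,x_{2d}$. In row $u$, the contribution of pair
$l$ to $\xi$ is constant if $D_{ul}=1\{x_{2l-1}=x_{2l}\}$. Otherwise it is uniform
on two values that differ by $2$. As the rows of $D$ are distinct, at most one row
has only constant contributions. Discard its block, if it has one.

In every remaining row, keep one random contribution and condition on the rest.
Then each remaining $g'\xi_{(j)}$ is a constant plus twice a uniform element of
$\{0,\ldots,2^k-1\}$, independently across blocks. For fixed $z$ and $\rho$, each
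such block satisfies (\ref{window}) with probability at most
$(4n+1)2^{-k}\le2^{-0.99k}$. All of them do so with probability at most
$2^{-0.99(m-2k)}$.

Finally we count the possible $\rho$. The number of integer vectors with
$\|\rho\|_2^2\le0.9025\,m$ is at most
\[
\Big(e^{0.55\times0.9025}\sum_{j\in\Z}e^{-0.55j^2}\Big)^m<3.93^m .
\]
Only those that match the row parities of $B$ can occur. These parities are
uniform, so the expected number of matching vectors is below $1.965^m$. A union
bound over $\rho$, $z$ and the first $2d$ signs gives probability at most
$4^dq^d\,1.965^m\,2^{-0.99(m-2k)}$. This is exponentially small, because
$2^{0.99}>1.98$.
\end{proof}

\section{Examples}\label{examples}

We first compare the bounds with earlier ones, and then apply them to two problems
in which exact balance is required.

\subsection{A comparison of bounds}

The table refers to polynomial $n\ge C_0m\log m$, with $C_0$ large, and to
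polynomial hardness assumptions. In each row the optimum meets the bound in the
last column with high probability, so the obstacle is purely computational.

\begin{center}\small
\begin{tabular}{llccc}
Model & Criterion & Optimum & Earlier reductions & Shown hard here\\ \hline
Bernoulli, $p\ge m^{\delta-1}$ & $\|Bx\|_\infty$ & $1$ & none known to us & $1$\\
Bernoulli, $p=1/2$ & $\|Bx\|_2/\sqrt m$ & $0.707\ldots$ & none known to us & $0.95$\\
Gaussian & either criterion & $O(\sqrt n\,2^{-n/m})$ & $m^{-\epsilon}$ & $2-\epsilon$
\end{tabular}
\end{center}

\subsection{Application: market split programs}

The market split benchmark of \citet{CD} has independent entries uniform on
$\{0,\ldots,99\}$, and asks for $y\in\{0,1\}^n$ with
$By=\lfloor B\mathbf 1/2\rfloor$. Any solution gives a signing
$x=\mathbf 1-2y$ of discrepancy at most one.

Each entry is a fair coin plus twice an independent integer. Its characteristic
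function is thus bounded in modulus by that of a fair coin, and its parity is that
coin. Propositions \ref{binary} and \ref{span} therefore hold for these entries as
they do for $p=1/2$, and the proof of Proposition \ref{sets} applies unchanged.
Under SIS, no efficient algorithm solves random market split programs with
noticeable probability, for any polynomial number $n\ge m$ of variables.

\subsection{Application: exact conditional inference}

Consider logistic regression of $y\in\{0,1\}^n$ on covariates held in the columns
of $B$. The statistic $By$ is sufficient, and exact tests compare $y$ with
responses drawn conditional on its value. Such draws are commonly sought by running
a Markov chain on the set of responses with the observed statistic \citep{DS}. For
random binary designs, even a single move is hard.

\begin{prop}
Assume SIS, and let $B$ follow the Bernoulli model with parameters as in Proposition
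\ref{sets}. Let $y$ be generated efficiently from $B$. Then no efficient algorithm,
given $B$ and $y$, has a noticeable probability of finding $\tilde y\in\{0,1\}^n$
with $\tilde y\ne y$ and $B\tilde y=By$. However, if the $y_i$ are independent given
$B$, with success probabilities in $[\theta,1-\theta]$, then an exact conditional
draw differs from $y$ with probability at least $1-(n+1)^m(1-\theta)^n$.
\end{prop}
\begin{proof}
Use step 2 in the proof of Proposition \ref{sets}, with $G$ supported on the first
$d\ell$ rows, and let $B$ consist of the first $n$ columns. Generate $y$ and run the
algorithm. On success, $\tilde y-y$ padded with zeros solves SIS.

For the second claim, condition on $B$. The chance that an exact draw repeats $y$ is
$\sum_\tau\sum_{y:By=\tau}\pr(y)^2/\pr(By=\tau)$. Each inner sum is at most
$\max_y\pr(y)\le(1-\theta)^n$, and $\tau$ takes at most $(n+1)^m$ values.
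\end{proof}

Thus for fixed $\theta$ and $n$ at least a large multiple of $m\log n$, the exact
conditional distribution cannot be sampled efficiently, even to within distance
$1/2$.

\section{Discussion}

The optimal colorings of random set systems, whose existence follows from local
limit theorems, cannot be found in polynomial time if worst-case lattice problems
are hard. For Gaussian vectors, hardness begins already when the signed sum is
asked to be a little shorter than twice a typical column. All of the reductions
remain valid for quantum algorithms when the assumptions are made against quantum
algorithms.

Some related questions remain open. We do not prove the conjecture of \citet{ANW}
for every constant: hardness is shown for discrepancy one, but not for discrepancy
two. Nor do we reach the algorithmic scale $\sqrt m$, or say anything new when $n$
is proportional to $m$, where signings of constant discrepancy typically do not exist.
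The constant in Proposition \ref{gauss} comes from the entropy of a Gaussian column,
which limits how coarse a lattice can be while residues remain uniform. Going beyond
it appears to need a different construction.

\begin{thebibliography}{99}\small

\bibitem[Ajtai(1996)]{Ajt} Ajtai, M. (1996). Generating hard instances of lattice
problems. {\it STOC}.

\bibitem[Altschuler and Niles-Weed(2022)]{ANW} Altschuler, D.~J. and J.~Niles-Weed
(2022). The discrepancy of random rectangular matrices. {\it Random Structures \&
Algorithms}.

\bibitem[Aubin et~al.(2019)]{APZ} Aubin, B., W.~Perkins, and L.~Zdeborov\'a (2019).
Storage capacity in symmetric binary perceptrons. {\it Journal of Physics A}.

\bibitem[Bansal(2010)]{Ban} Bansal, N. (2010). Constructive algorithms for
discrepancy minimization. {\it FOCS}.

\bibitem[Bansal and Meka(2020)]{BM} Bansal, N. and R.~Meka (2020). On the discrepancy
of random low degree set systems. {\it Random Structures \& Algorithms}.

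\bibitem[Bogdanov et~al.(2025)]{BRVV} Bogdanov, A., A.~Rosen, N.~Vafa, and
V.~Vaikuntanathan (2025). Adaptive robustness of hypergrid Johnson--Lindenstrauss.
Preprint.

\bibitem[Bogdanov et~al.(2026)]{BRV} Bogdanov, A., A.~Rosen, and N.~Vafa (2026).
Statistically undetectable backdoors in deep neural networks. arXiv:2607.09532.

\bibitem[Boneh et~al.(2013)]{BLMR} Boneh, D., K.~Lewi, H.~Montgomery, and
A.~Raghunathan (2013). Key homomorphic PRFs and their applications. {\it CRYPTO}.

\bibitem[Cornu\'ejols and Dawande(1999)]{CD} Cornu\'ejols, G. and M.~Dawande (1999).
A class of hard small 0-1 programs. {\it INFORMS Journal on Computing}.

\bibitem[Debris-Alazard et~al.(2023)]{DDRT} Debris-Alazard, T., L.~Ducas, N.~Resch,
and J.-P. Tillich (2023). Smoothing codes and lattices: systematic study and new
bounds. {\it IEEE Transactions on Information Theory}.

\bibitem[Diaconis and Sturmfels(1998)]{DS} Diaconis, P. and B.~Sturmfels (1998).
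Algebraic algorithms for sampling from conditional distributions. {\it Annals of
Statistics}.

\bibitem[Ezra and Lovett(2019)]{EL} Ezra, E. and S.~Lovett (2019). On the Beck--Fiala
conjecture for random set systems. {\it Random Structures \& Algorithms}.

\bibitem[Franks and Saks(2020)]{FS} Franks, C. and M.~Saks (2020). On the discrepancy
of random matrices with many columns. {\it Random Structures \& Algorithms}.

\bibitem[Gamarnik et~al.(2022)]{GKPX} Gamarnik, D., E.~C. K{\i}z{\i}lda\u{g},
W.~Perkins, and C.~Xu (2022). Algorithms and barriers in the symmetric binary
perceptron model. {\it FOCS}.

\bibitem[Goldwasser et~al.(2010)]{GKPV} Goldwasser, S., Y.~T. Kalai, C.~Peikert, and
V.~Vaikuntanathan (2010). Robustness of the learning with errors assumption.
{\it Innovations in Computer Science}.

\bibitem[Hoberg and Rothvoss(2019)]{HR} Hoberg, R. and T.~Rothvoss (2019). A
Fourier-analytic approach for the discrepancy of random set systems. {\it SODA}.

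\bibitem[Kuperberg et~al.(2017)]{KLP} Kuperberg, G., S.~Lovett, and R.~Peled (2017).
Probabilistic existence of regular combinatorial structures. {\it Geometric and
Functional Analysis}.

\bibitem[Lovett and Meka(2015)]{LM} Lovett, S. and R.~Meka (2015). Constructive
discrepancy minimization by walking on the edges. {\it SIAM Journal on Computing}.

\bibitem[Luzzi et~al.(2023)]{LLB} Luzzi, L., C.~Ling, and M.~R. Bloch (2023). Optimal
rate-limited secret key generation from Gaussian sources using lattices. {\it IEEE
Transactions on Information Theory}.

\bibitem[Micciancio and Peikert(2012)]{MP} Micciancio, D. and C.~Peikert (2012).
Trapdoors for lattices: simpler, tighter, faster, smaller. {\it EUROCRYPT}.

\bibitem[Micciancio and Regev(2007)]{MR} Micciancio, D. and O.~Regev (2007).
Worst-case to average-case reductions based on Gaussian measures. {\it SIAM Journal
on Computing}.

\bibitem[Potukuchi(2018)]{Pot} Potukuchi, A. (2018). Discrepancy in random hypergraph
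models. arXiv:1811.01491.

\bibitem[Regev(2009)]{Reg} Regev, O. (2009). On lattices, learning with errors, random
linear codes, and cryptography. {\it Journal of the ACM}.

\bibitem[Turner et~al.(2020)]{TMR} Turner, P., R.~Meka, and P.~Rigollet (2020).
Balancing Gaussian vectors in high dimension. {\it COLT}.

\bibitem[Vafa and Vaikuntanathan(2025)]{VV} Vafa, N. and V.~Vaikuntanathan (2025).
Symmetric perceptrons, number partitioning and lattices. arXiv:2501.16517.

\end{thebibliography}

\end{document}
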